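\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[in]{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\hC}{\widehat{C}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Embedded flexible polyhedra in spaces of constant curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Euclidean space~$\E^n$ and the Lobachevsky space~$\Lambda^n$ of every dimension $n\ge 3$ contain embedded flexible polyhedra homeomorphic to the sphere. For $n\ge 4$, all flexible polyhedra known in these spaces so far had self-intersections. The same construction gives arbitrarily small embedded flexible polyhedra in the spheres~$\bS^n$. The polyhedra are assembled from the solution sets of two linear complementarity problems, and their flexion is given by an explicit formula.
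\end{abstract}

\maketitle

\section{Introduction}

By Cauchy's theorem~\cite{Cau13}, the boundary of a convex polytope cannot change its shape while all its faces keep theirs. Without convexity such deformations may exist. Bricard~\cite{Bri97} found all flexible octahedra in~$\E^3$, and each of them intersects itself. An embedded flexible polyhedron appeared only eighty years later, in the work of Connelly~\cite{Con77},~\cite{Con78}. Kuiper~\cite{Kui79} observed that such examples carry over to~$\bS^3$ and~$\Lambda^3$. Today one knows embedded flexible polyhedra in~$\E^3$ with only eight vertices~\cite{GGLS}, and others in which no dihedral angle is constant~\cite{AV24}.

Let us fix the terminology. Let $\X^n$ be $\E^n$, $\bS^n$, or~$\Lambda^n$. A \textit{polyhedron\/} in~$\X^n$ is a mapping of a closed connected triangulated $(n-1)$-manifold to~$\X^n$ that takes each simplex to a geodesic simplex. It is \textit{embedded\/} if this mapping is injective. An \textit{embedded flexible polyhedron\/} is a continuous family of embedded polyhedra, parametrized by an interval, that have the same triangulation and the same edge lengths and are pairwise non-congruent.

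The first flexible polyhedra in~$\E^4$ were cross-polytopes found by Walz and Stachel, see~\cite{Sta00}. Gaifullin~\cite{Gai14} constructed and classified flexible cross-polytopes in all spaces~$\X^n$, and thereby showed that flexible polyhedra exist in every dimension if self-intersections are allowed. His simplest Euclidean family was recently studied synthetically by Stachel~\cite{Sta26}. In~\cite{Gai15} Gaifullin proved that some flexible cross-polytopes in an open hemisphere of~$\bS^n$ are embedded. These lie close to a great sphere, so they give nothing in the other two geometries. Whether embedded flexible polyhedra exist in~$\E^n$ or~$\Lambda^n$ for $n\ge 4$ is recorded as an open question in \cite{Gai15}, \cite{Gai15b}, \cite{Gai17}, and~\cite{GI18}. To our knowledge, it has not been answered for any such~$n$.

Here we answer it for all~$n$. Each of the spaces $\E^n$, $\bS^n$, and~$\Lambda^n$, $n\ge 3$, contains embedded flexible polyhedra that are homeomorphic to the sphere and have arbitrarily small diameter (Theorem~\ref{theorem_main}).

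One reason to want embedded examples is the Bellows Theorem. The volume of a flexible polyhedron in~$\E^n$ is constant, as was proved by Sabitov~\cite{Sab98} for $n=3$ and by Gaifullin~\cite{Gai14b} in general. Gaifullin and Ignashchenko~\cite{GI18} proved the same for the Dehn invariant. For $n\ge 4$ there was no flexible polyhedron to which these theorems could be applied in their literal sense, as statements about a body bounded by the surface.

We start with two coinciding copies of a flexible, nearly flat polyhedral sheet. A local modification of a sheet, which we call a \textit{crinkle\/}, lifts it in one place and sends a flap downwards in another. We put one crinkle on the upper copy and another, turned upside down, on the lower copy, and discard the part where the copies still coincide. The crinkles are shaped so that the flap of each starts inside the gap opened by the other, and crosses the opposite sheet within a single flat panel. These two panels are then pushed out of the way.

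Several ingredients have precedents. The word ``crinkle'' and the device of pushing a face out of the way are Connelly's. For a single family of creases, our formula for the flexion is Gaifullin's parametrization of the simplest cross-polytopes~\cite[Sect.~5]{Gai14}, extended to any number of creases. Embeddedness is obtained near a flat position, as in~\cite{Gai15}. The elimination step in Lemma~\ref{lem_pivot} is a form of the refactorization of a product of two rotations, cf.~\cite{HSS13}. Finally, we superpose two families of creases whose heights are multiplied by~$u$ and by~$1/u$, as in the classical bending of translational surfaces, cf.~\cite{SG31}. This is what allows the two crinkles to be designed independently.

Section~\ref{section_crinkles} introduces sheets and crinkles. In Section~\ref{section_flex} we write down the flexion and reduce the problem to one about piecewise linear functions. Section~\ref{section_main} deduces the main theorem from two lemmas on the existence of crinkles of special shapes, and Section~\ref{section_exist} proves these lemmas. We close with some remarks and two problems in Section~\ref{section_concl}.

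\section{Sheets and crinkles}\label{section_crinkles}

Throughout the paper, $n\ge 3$, $d=n-1$, and $\Pi$ is a $d$-dimensional Euclidean space. We write PL for ``piecewise linear''.

\begin{defin}
A \textit{system\/} is a finite family of non-constant affine functions~$\ell_p$ on~$\Pi$, $p\in I$, whose gradients~$\xi_p$ have pairwise distinct squared lengths $\mu_p=|\xi_p|^2$.
\end{defin}

To a system we assign the matrix $M=(M_{pq})$, where
\begin{equation}\label{eq_M}
M_{pq}=1+r_{pq},\qquad r_{pp}=0,\qquad r_{pq}=\frac{|\xi_p-\xi_q|^2}{\mu_p-\mu_q}\quad\text{for }p\ne q,
\end{equation}
and the following functions of $(X,z)\in\Pi\times\R^I$:
\begin{equation}\label{eq_w}
w_p=\ell_p(X)+\sum_q M_{pq}z_q,\qquad f=\sum_p z_p.
\end{equation}
Up to transposition and conjugation by a diagonal matrix, $M$ is given by the same formula as the matrix~$H$ in~\cite[Sect.~5]{Gai14}. Since $r_{pq}=-r_{qp}$, we have
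\begin{equation}\label{eq_energy}
z^TMz=f^2.
\end{equation}

\begin{lem}\label{lem_pivot}
All principal minors of~$M$ are positive. Let $A\subset I$, and use the equations $w_p=0$, $p\in A$, to eliminate the variables~$z_p$, $p\in A$. Then for $j\notin A$ we have
$$
\partial f/\partial z_j=c_j,\qquad \partial w_j/\partial z_j=c_j^2,
$$
where $c_j$ is a non-zero number of the same sign as $\prod_{p\in A}(\mu_j-\mu_p)$. If $i,j\notin A$ and $\mu_i>\mu_j$, then $\partial w_i/\partial z_j$ has the same sign as~$c_ic_j$.
\end{lem}

\begin{proof}
Fix $p$. For $q\ne p$ put $r_q=r_{qp}$, $\nu_q=\mu_q-\mu_p$, and $\ell'_q=(\ell_q-\ell_p)/r_q-\ell_p$. We have
\begin{gather*}
|\xi_q-\xi_p|^2=r_q\nu_q,\qquad 2(\xi_q-\xi_p)\cdot\xi_p=(1-r_q)\nu_q,\\
2(\xi_q-\xi_p)\cdot(\xi_j-\xi_p)=r_q\nu_q+r_j\nu_j-r_{qj}(\nu_q-\nu_j).
\end{gather*}
It follows that $|\xi'_q|^2=\mu_q$, so the functions~$\ell'_q$ form a system, and that $r'_{qj}=(r_{qj}-r_q+r_j)/(r_qr_j)$. Equivalently,
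$$
M_{qj}-M_{qp}M_{pj}=r_qr_jM'_{qj}.
$$
The left-hand side is the Schur complement of the entry $M_{pp}=1$. Hence the assertion on minors follows by induction on~$|I|$.

Moreover, after $z_p$ is eliminated, the variables $z'_q=r_qz_q$ and $w'_q=w_q/r_q$ are related by~\eqref{eq_w} for the new system, and $f=-\ell_p+\sum_q z'_q$. Eliminate all $z_p$, $p\in A$, in turn, and let $c_j$ be the product of the successive factors~$r_j$. The remaining assertions follow, because the matrix of the final system has $M_{jj}=1$, and $M_{ij}>1$ whenever $\mu_i>\mu_j$.
\end{proof}

In particular, for each $A\subset I$ the plane
$$
E_A=\{(X,z)\mid w_p=0\text{ for }p\in A,\ \ z_p=0\text{ for }p\notin A\}
$$
projects bijectively onto~$\Pi$. We shall use the basic theorem on the linear complementarity problem, see~\cite{STW58} and~\cite[Theorem~3.3.7]{CPS92}.

\begin{propos}\label{propos_LCP}
Let $J$ be a square matrix with positive principal minors. For each vector~$k$ there is a unique vector $z\ge 0$ such that $w=k+Jz\ge 0$ and $z_pw_p=0$ for all~$p$. It is a continuous PL function of~$k$.
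\end{propos}

By a change of signs, the same holds if both inequalities $z_p\ge0$, $w_p\ge 0$ are reversed for some of the indices.

Now suppose that $I$ consists of two distinguished indices $a$ and~$b$ and of other indices, called \textit{walls\/}, and that $\mu_p<\mu_b<\mu_a$ for all walls~$p$. Consider the conditions
\begin{align}
z_p&\ge 0,& w_p&\ge 0,& z_pw_p&=0\quad\text{for all walls $p$},\tag{W}\\
z_a&\le 0,& w_a&\le 0,& z_aw_a&=0,\tag{A}\\
z_b&\ge 0,& w_b&\le 0,& z_bw_b&=0.\tag{B}
\end{align}

The \textit{ground sheet\/}~$G$ is the set given by (W) and $z_a=z_b=0$. It has exactly one point over each $X\in\Pi$, and we often identify it with~$\Pi$. Denote the values of $f$, $w_a$, $w_b$ at this point by $f_0(X)$, $W_a(X)$, $W_b(X)$. The \textit{pieces\/} of~$W_b$ are the affine functions of~$X$ obtained by restricting~$w_b$ to the planes~$E_A$, where $A$ is any set of walls. By~\eqref{eq_energy}, on~$G$ we have $f_0^2=-\sum z_p\ell_p(X)$. Hence
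\begin{equation}\label{eq_f0}
0\le f_0(X)\le\max\Bigl(0,\ \max_{p\text{ a wall}}\bigl(-\ell_p(X)\bigr)\Bigr).
\end{equation}
The function $g=f-f_0(X)$ measures height above the ground sheet.

Let $\hC$ be the set given by (W), (A), and~(B), and let $D$ be its projection to~$\Pi$.

\begin{lem}\label{lem_order}
\textnormal{(1)} Over each $X\in D$ the set~$\hC$ has exactly one point~$P_1$ with $z_b=0$ and exactly one point~$P_2$ with $w_b=0$. They depend continuously on~$X$ and coincide if $X\in\partial D$.

\textnormal{(2)} At every point of\/ $\hC\setminus G$ with $w_a\ne 0$ we have $g>0$.

\textnormal{(3)} Let $P_0$ be the point of~$G$ over $X\in D$. If $W_a(X)<0$, then $P_1=P_0$. If $W_a(X)\ge 0$, then $g(P_2)\le g(P_1)\le g(P_0)$, and each inequality is strict unless the two points coincide.
\end{lem}

\begin{proof}
Fix $X$ and regard $z_b=\zeta\ge 0$ as a parameter. By Proposition~\ref{propos_LCP}, conditions (W) and~(A) determine a point~$P(\zeta)$, and conditions (W) and $z_a=0$ determine a point~$P^*(\zeta)$. Both are PL in~$\zeta$, and Lemma~\ref{lem_pivot} applies on each interval of linearity.

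Along~$P(\zeta)$ the function~$w_b$ increases strictly to infinity. So $X\in D$ if and only if $w_b\le 0$ at $P_1=P(0)$, and then $P_2$ exists and is unique. The point~$P_2$ is continuous in~$X$, since it solves the complementarity problem with $z_b\ge0$, $w_b\ge 0$. This proves~(1).

Along~$P^*(\zeta)$ both $f$ and~$w_a$ increase strictly. A point as in~(2) has the form~$P^*(\zeta)$ with $\zeta>0$, which proves~(2).

If $W_a(X)\le 0$, then $P_1=P_0$. If $W_a(X)>0$, then $z_a<0$ at~$P_1$. Letting $z_a$ decrease from~$0$ to this value, subject to (W) and $z_b=0$, we see that $g(P_1)<0$. Finally, let $W_a(X)\ge 0$ and $\zeta>0$. Then $w_a>0$ at~$P^*(\zeta)$, so $z_a<0$ at~$P(\zeta)$. Thus $z_a$ is among the eliminated variables. Since $a$ is the only index with $\mu_a>\mu_b$, the function~$f$ decreases strictly along~$P(\zeta)$.
\end{proof}

\begin{defin}
A connected component~$C$ of~$\hC$ is called a \textit{crinkle\/} if it is a PL $d$-sphere, its \textit{base\/} $\Omega=C\cap G$ is a PL $d$-ball, and $\Int\Omega$ consists exactly of those points of~$\Omega$ at which $W_a<0$ and $W_b<0$. The \textit{flap\/} of~$C$ is the set of its points with $w_a=0$.
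\end{defin}

\begin{cor}\label{cor_inj}
For a crinkle~$C$, the mapping $(X,z)\mapsto(X,g)$ is injective on $(G\cup C)\setminus\Int\Omega$.
\end{cor}

\begin{proof}
Since $C$ is compact, it lies over a compact component of~$D$. This component has non-empty boundary, so $C$ contains both $P_1$ and~$P_2$ over each of its points~$X$. If $W_a(X)\ge 0$, apply Lemma~\ref{lem_order}(3). If $W_a(X)<0$, then either $P_0=P_1=P_2$, or $W_b(X)<0$ and the point $P_0=P_1$ has been removed.
\end{proof}

\begin{remark}
For a picture, take $\Pi=\R$, no walls, $\ell_b=x-8$, and $\ell_a=-3x$. In the $(x,g)$-plane, $C$ is the crossed quadrangle with vertices $(8,0)$, $(4,4)$, $(-4,-12)$, $(0,0)$. Its base is the horizontal side, and its flap consists of the two sides through $(-4,-12)$. Replacing the base by the rest of the $x$-axis gives an embedded zigzag. In higher dimensions the walls serve to close the crinkle up in the other directions.
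\end{remark}

\section{Simultaneous flexion of two systems}\label{section_flex}

Let $I_1$ and $I_2$ be disjoint finite sets. In a real vector space with a symmetric bilinear form, take a unit vector~$\bm$ and vectors~$\bn_p$, $p\in I_1\cup I_2$, orthogonal to it. Suppose that the numbers $\mu_p=\langle\bn_p,\bn_p\rangle$ are positive, and pairwise distinct within each~$I_i$. Let $\varepsilon>0$ be small. If $p$ and~$q$ lie in the same set~$I_i$, define $M_{pq}$ by~\eqref{eq_M} with $\bn_p$ in place of~$\xi_p$, and put $\beta_{pq}=0$. If they lie in different sets, put
$$
\beta_{pq}=\frac{\varepsilon^4\langle\bn_p,\bn_q\rangle-\varepsilon^2}{1-\varepsilon^4\mu_p\mu_q},\qquad M_{pq}=-2\mu_p\beta_{pq}.
$$
For $u>0$, put $t_p=\varepsilon u$ if $p\in I_1$, and $t_p=-\varepsilon/u$ if $p\in I_2$. For a vector $Y\perp\bm$, put
\begin{equation}\label{eq_F}
F_u(Y,z)=Y+2\sum_p z_p\,\frac{t_p\bm+t_p^2\bn_p}{1+\mu_pt_p^2},\qquad
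w_p=\langle\bn_p,Y\rangle+\sum_qM_{pq}z_q.
\end{equation}

\begin{lem}\label{lem_identity}
Let $\kappa_p(u)=t_p^2/(1+\mu_pt_p^2)$. Then
\begin{equation}\label{eq_identity}
\langle F_u(Y,z),F_u(Y',z')\rangle=\langle Y,Y'\rangle+4\sum_{p,q}\beta_{pq}z_pz'_q+2\sum_p\kappa_p(u)(z_pw'_p+z'_pw_p).
\end{equation}
\end{lem}

\begin{proof}
After expanding the left-hand side, it remains to check that
$$
\frac{t_pt_q+t_p^2t_q^2\langle\bn_p,\bn_q\rangle}{(1+\mu_pt_p^2)(1+\mu_qt_q^2)}=\beta_{pq}+\frac{M_{pq}\kappa_p+M_{qp}\kappa_q}{2}.
$$
For $p=q$ both sides equal~$\kappa_p$. For distinct $p,q$ in the same set we have $t_p=t_q$ and $M_{pq}=2(\mu_p-\langle\bn_p,\bn_q\rangle)/(\mu_p-\mu_q)$, and the equality is a partial fraction decomposition. For $p,q$ in different sets it follows from $t_pt_q=-\varepsilon^2$ and
\[
\frac{1-\mu_p\mu_qt_p^2t_q^2}{(1+\mu_pt_p^2)(1+\mu_qt_q^2)}=1-\mu_p\kappa_p-\mu_q\kappa_q.\qedhere
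\]
\end{proof}

Now take two systems on~$\Pi$ with index sets $I_1$ and~$I_2$. Each has its own functions~$w_p$ and its own height, $f^{(1)}$ or~$f^{(2)}$. Let $\Sigma\subset\Pi\times\R^{I_1}\times\R^{I_2}$ be given by $z_pw_p=0$ for all $p\in I_1\cup I_2$. It is the union of the $d$-planes~$E_A$, $A\subset I_1\cup I_2$. The functions $z_p$, $p\in A$, and $w_p$, $p\notin A$, cut~$E_A$ by their zero sets into convex \textit{cells\/}.

We call the pair of systems \textit{generic\/} if, on every~$E_A$, any collection of these functions with a common zero has linearly independent gradients. The gradients do not depend on the constant terms of the~$\ell_p$, whereas the constant terms of these functions are obtained from those of the~$\ell_p$ by an invertible linear map. Hence any pair can be made generic by an arbitrarily small change of the constant terms.

\begin{propos}\label{propos_flex}
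Consider a generic pair of systems and a number $s>0$, and put $\pi(X,z)=(X,\,sf^{(1)}-f^{(2)})$. Let $S\subset\Sigma$ be a closed connected $d$-manifold that is a union of cells. Let $\Delta_1,\Delta_2\subset S$ be disjoint convex $d$-polytopes, each lying in one of the planes~$E_A$, and let $S_0$ be the complement in~$S$ of their interiors. Suppose that
\begin{enumerate}
\item the restriction of~$\pi$ to~$S_0$ extends to a PL embedding $\pi'\colon S\to\Pi\times\R$,
\item $z_p(P)\ne 0$ and $w_p(P')\ne 0$ for some index~$p$ and some $P,P'\in S_0$.
\end{enumerate}
Then each of the spaces $\E^n$, $\bS^n$, $\Lambda^n$ contains embedded flexible polyhedra homeomorphic to~$S$ and of arbitrarily small diameter.
\end{propos}

\begin{proof}
For $K\ne 0$, equip the space $\Pi\times\R\times\R$ of triples $(X,h,x_0)$ with the form $|X|^2+h^2+x_0^2/K$. The part $x_0>0$ of the quadric where this form equals~$1/K$ is a hemisphere or a Lobachevsky space of curvature~$K$. Central projection to the hyperplane $x_0=1$ is a chart in which geodesic simplices are straight. For $K=0$ we take this hyperplane itself, with the Euclidean metric.

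Write $\ell_p(X)=\xi_p\cdot X+k_p$, and put
$$
\bm=(0,1,0),\qquad \bn_p=(\xi_p,0,Kk_p),\qquad Y=(X,0,1).
$$
Then $\langle\bn_p,Y\rangle=\ell_p(X)$ and $\langle\bn_p,\bn_q\rangle=\xi_p\cdot\xi_q+Kk_pk_q$. For $K=0$ we take these two equalities as definitions, and apply Lemma~\ref{lem_identity} to differences of points. Formula~\eqref{eq_F} now defines new functions~$w_p$, and hence new planes~$E_A(\varepsilon,K)$. They tend to the old ones as $(\varepsilon,K)\to(0,0)$.

If two points lie in the same plane~$E_A(\varepsilon,K)$, then the last sum in~\eqref{eq_identity} vanishes. Therefore, as $u$ varies, the image of this plane under~$F_u$ moves as a rigid piece of a hyperplane. Choose a continuous family of isometries of the whole space that realizes this motion.

By genericity, each cell of~$S$ is a simple polytope that keeps its face structure under a small change of all its defining inequalities. Two cells meet in the face given by $z_p=w_p=0$ for those~$p$ in which their defining conditions differ, and this also persists. So, matching the barycentres of faces, we get a PL homeomorphism~$\psi$ of~$S$ onto the union of the corresponding new cells. It tends to the identity as $(\varepsilon,K)\to(0,0)$.

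Fix a triangulation of~$S$ that refines the barycentric subdivision, has $S_0$ as a subcomplex, and makes $\pi'$ linear on simplices. Let $u_0=\sqrt{s}$. Place each vertex $v\in S_0$ at~$F_u(\psi(v))$. Let $v$ be a vertex inside $\Delta_i\subset E_A$, with $\pi'(v)=(X,h)$. For $u=u_0$ place it at the point $(X,2\varepsilon h/u_0)$ of the chart, and for other~$u$ move it by the isometries chosen for~$E_A$. Then all edge lengths are independent of~$u$.

Put $u=u_0$ and multiply the last coordinate of the chart by~$u_0/(2\varepsilon)$. By~\eqref{eq_F}, the position of every vertex~$v$ then tends to~$\pi'(v)$ as $(\varepsilon,K)\to(0,0)$. A simplexwise linear embedding of a finite complex remains an embedding when its vertices are moved slightly. Hence, for all sufficiently small $\varepsilon>0$ and~$|K|$, our polyhedron is embedded for $u=u_0$, and so for all~$u$ near~$u_0$.

For small~$\varepsilon$ the functions~$\kappa_p$ are rational in~$u^2$ with pairwise distinct poles. So no non-trivial linear combination of them is constant. Take the points $P,P'$ from condition~(2); note that $w_p(P)=z_p(P')=0$. By~\eqref{eq_identity}, the distance between $F_u(\psi(P))$ and $F_u(\psi(P'))$ is a non-constant analytic function of~$u$. On an interval where it is strictly monotone, the polyhedra are pairwise non-congruent.

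Finally, rescale the metric to make the curvature~$\pm1$, or apply a homothety if $K=0$. Since $|K|$ can be arbitrarily small, so can the diameter.
\end{proof}

\section{Embedded flexible polyhedra}\label{section_main}

\begin{theorem}\label{theorem_main}
Let $\X^n$ be $\E^n$, $\bS^n$, or~$\Lambda^n$, where $n\ge 3$. Then $\X^n$ contains embedded flexible polyhedra that are homeomorphic to the $(n-1)$-dimensional sphere and have arbitrarily small diameter.
\end{theorem}

Put
$$
m=n-2,\qquad \rho=\frac1{40m^2},\qquad \gamma=\frac{\rho}{200}.
$$
From now on, $\Pi$ is the space $\R\times\R^m$ of pairs $(x,y)$ with the metric $dx^2+\theta^{-2}|dy|^2$, where $\theta>0$ is small. Here $|\cdot|$ is the standard norm on~$\R^m$. Thus the gradient of a function $\alpha x+v\cdot y+k$ has squared length $\alpha^2+\theta^2|v|^2$.

We need two crinkles, which we call the \textit{wedge\/} and the \textit{funnel\/}. They are described in the next two lemmas, proved in Section~\ref{section_exist}. In each lemma, all assertions remain true after a sufficiently small change of the constant terms of the system.

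\begin{lem}[Wedge]\label{lem_wedge}
For every $\eta>0$ and all sufficiently small~$\theta$, there exist a system, a crinkle~$C$ with base~$\Omega$, and a point $o=(6,y^o)$ such that:
\begin{enumerate}
\item The cube $U=\{|x-6|\le\rho,\ |y_i-y_i^o|\le\rho\}$ lies in~$\Int\Omega$. The part of $C\setminus G$ over~$U$ lies in one plane~$E_A$ and has $g>1$. Besides, $g<9$ everywhere on~$C$.
\item The flap lies over the set $|x|<9/2$, $|y-y^o|<6/5$.
\item All points of~$C$ with $g\le-\eta$ lie over the open convex set~$V$ on which $\ell_p>0$ for all walls~$p$.
\item All pieces of~$W_b$ are negative at~$o$.
\end{enumerate}
\end{lem}

\begin{lem}[Funnel]\label{lem_funnel}
There is an $\eta>0$ such that, for all sufficiently small~$\theta$, there exist a system and a crinkle~$C$ with base~$\Omega$ such that:
\begin{enumerate}
\item The set $B=\{3/2\le x\le 21/2,\ |y|\le 6/5\}$ lies in~$\Int\Omega$. The part of $C\setminus G$ over~$B$ lies in one plane~$E_A$ and has $g>\eta$.
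\item On the flap,
\begin{equation}\label{eq_flap}
x<2\gamma,\qquad |y|<5\gamma-2x,\qquad 2\gamma-3x<-g<8\gamma-6x.
\end{equation}
\item The part of~$G$ over the box $Q=\{-100\gamma\le x\le-\gamma,\ |y_i|\le 140\gamma\}$ lies in one plane~$E_A$.
\item All pieces of~$W_b$ are negative at the origin.
\end{enumerate}
\end{lem}

The order of the quantifiers matters. The funnel opens only a very narrow gap~$\eta$, but the wedge can be adapted to any~$\eta$.

\begin{proof}[Proof of Theorem~\ref{theorem_main}]
Take $\eta$ from Lemma~\ref{lem_funnel}, and then take $\theta$ small enough for both lemmas. Objects belonging to the wedge get the subscript~$1$, and those belonging to the funnel get the subscript~$2$. Move the wedge by the isometry $(x,y)\mapsto(6-x,\,y-y^o)$. Then $o$ is the origin, $U$ is the cube $\{|x|\le200\gamma,\ |y_i|\le 200\gamma\}$, and the flap of~$C_1$ lies over~$\Int B$. Change the constant terms slightly to make the pair of systems generic. By~\eqref{eq_flap}, every point of the flap of~$C_2$ satisfies
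\begin{equation}\label{eq_impl}
-g_2\le 200\gamma\ \Longrightarrow\ X\in U,\qquad\qquad 20\gamma\le-g_2\le 200\gamma\ \Longrightarrow\ X\in\Int Q.
\end{equation}
Indeed, $-g_2\le200\gamma$ gives $x>-66\gamma$ and $|y|<137\gamma$, while $-g_2\ge20\gamma$ gives $x<-2\gamma$.

\textbf{Step 1.} We show that $\Omega=\Omega_1\cup\Omega_2\subset\Pi$ is a ball with interior $\Int\Omega_1\cup\Int\Omega_2$.

Let $X\in\Omega$ lie in neither of the two interiors, and let $i$ be any index with $X\in\Omega_i$. If $W_a$ of the $i$th system vanished at~$X$, then $X$ would be a point of the flap of~$C_i$ with $g_i=0$. It would then lie in $B\subset\Int\Omega_2$ or in $U\subset\Int\Omega_1$, which is not so. Hence $\Omega_i$ is given near~$X$ by the single inequality $W_b\le 0$, and $W_b(X)=0$. Since all pieces of~$W_b$ are negative at~$o$, this function increases strictly near~$X$ along the ray from~$o$.

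Thus the points of this ray just before~$X$ lie in~$\Int\Omega$, and those just after~$X$ lie outside~$\Omega$. So $X\in\partial\Omega$, and a ray from~$o$ that has left~$\Omega$ cannot return. As $o\in\Int\Omega_1$, each ray from~$o$ meets~$\partial\Omega$ exactly once. This proves the claim.

\textbf{Step 2.} We construct a sphere $S\subset\Sigma$. Regard~$\Omega$ as a subset of~$G_1$, take the set $(\Omega\cup C_1)\setminus\Int\Omega_1$, and lift it to~$\Sigma$ by giving the variables of the second system their values on~$G_2$. Call the result~$S^+$. Define $S^-$ in the same way with the systems interchanged.

The set $C_i\setminus\Int\Omega_i$ is a ball with boundary~$\partial\Omega_i$, see~\cite[Ch.~3]{RS72}. So both $S^+$ and~$S^-$ are homeomorphic to~$\Omega$ relative to~$\partial\Omega$. By Step~1, they meet exactly along~$\partial\Omega$. Hence $S=S^+\cup S^-$ is a $d$-sphere. It is a union of cells, because $G_i$ and~$\hC_i$ are defined by sign conditions.

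\textbf{Step 3.} We locate the double points of~$\pi$ on~$S$ for $s=20\gamma$. Put $h=sg_1-g_2$. The mappings $\pi$ and $(X,z)\mapsto(X,h)$ differ by a PL homeomorphism of~$\Pi\times\R$, so we work with the latter. We have $h=sg_1<180\gamma$ on~$S^+$, and $h=-g_2$ on~$S^-$. Over each point of~$U$ there is exactly one point of~$S^+$, at a height $h^+(X)>20\gamma$. Over each point of~$B$ there is exactly one point of~$S^-$, at a height $h^-(X)<-\eta$.

By Lemma~\ref{lem_order}(2), the points of~$C_1$ with $g_1\le-\eta$ belong to the flap. So they project to a compact subset of the open convex set $V\cap\Int B$. Choose a convex $d$-polytope $Q'\subset V\cap\Int B$ that contains this subset in its interior. Since $s<1$,
\begin{equation}\label{eq_low}
\text{all points of $S^+$ with $h\le-\eta$ lie over $\Int Q'$.}
\end{equation}
Let $\Delta_1$ be the part of~$S^-$ over~$Q'$, and let $\Delta_2$ be the part of~$S^+$ over~$Q$. Over~$V$ all variables of~$G_1$ vanish. Together with assertion~(1) of both lemmas and assertion~(3) of Lemma~\ref{lem_funnel}, this shows that each~$\Delta_i$ is a convex polytope in one plane~$E_A$.

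By Corollary~\ref{cor_inj}, the mapping is injective on~$S^+$ and on~$S^-$. Suppose that $P^+\in S^+$ and $P^-\in S^-$ have the same image. If neither lies in a flap, then Lemma~\ref{lem_order}(2) gives $h(P^+)\ge0\ge h(P^-)$. Equality forces both points to lie in both ground sheets, so $P^+=P^-$. If $P^+$ lies in the flap of~$C_1$, then $X\in B$ and $h<-\eta$, so $P^-\in\Int\Delta_1$ by~\eqref{eq_low}. If $P^-$ lies in the flap of~$C_2$, then $h<180\gamma$ gives $X\in U$ by~\eqref{eq_impl}. Hence $h>20\gamma$, and \eqref{eq_impl} shows that $P^+\in\Int\Delta_2$. Thus the mapping is injective on $S_0=S\setminus\Int(\Delta_1\cup\Delta_2)$.

\textbf{Step 4.} We replace $\Delta_1$ and~$\Delta_2$ by caps that enclose the flaps. For a large number~$L$, consider the disjoint PL $n$-balls
\begin{align*}
R_1&=\{(X,h)\mid X\in Q',\ -L\le h\le h^-(X)\},\\
R_2&=\{(X,h)\mid X\in Q,\ h^+(X)\le h\le 200\gamma\}\cup\bigl([-L,L]^d\times[200\gamma,L]\bigr).
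\end{align*}
The image of~$\Delta_i$ is a face of~$R_i$. Let $\Gamma_i$ be the rest of~$\partial R_i$; its closure is a PL $d$-ball.

The set~$\Gamma_1$ misses the image of~$S^-$, which has only one point over each $X\in Q'$. It misses the image of~$S^+$ by~\eqref{eq_low}. The set~$\Gamma_2$ misses the image of~$S^+$, which has only one point over each $X\in Q$ and stays below the height~$180\gamma$. It also misses the image of~$S^-$. Indeed, the points of~$S^-$ with $h\ge20\gamma$ belong to the flap. Those with $h\le200\gamma$ lie over~$\Int Q$, and the higher ones lie inside the large box.

Mapping $\Delta_i$ onto the closure of~$\Gamma_i$, we extend $\pi|_{S_0}$ to a PL embedding of~$S$. Finally, over a point of $U\setminus Q$ the variable~$z_b$ of the wedge is non-zero on~$S^+$, and its function~$w_b$ is non-zero on~$S^-$. The theorem now follows from Proposition~\ref{propos_flex}.
\end{proof}

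\section{Existence of crinkles}\label{section_exist}

\subsection{The wedge: Proof of Lemma~\ref{lem_wedge}}

Let $\varphi$ be small and $0<\theta\le\varphi^4$. The walls are $p=1,\dots,m$, and
$$
\ell_p=-\alpha_px+\frac{\varphi}{\theta}\,y_p,\qquad \ell_b=x+8(y_1+\dots+y_m)-8,\qquad \ell_a=-3x,
$$
where $\alpha_p=\sqrt{1-(p+1)\varphi^2}$. Then $\mu_p=1-p\varphi^2$, $\mu_b=1+64m\theta^2$, and $\mu_a=9$. All estimates below refer to $\varphi\to0$ and are uniform in~$\theta$. For walls $p,q$, formula~\eqref{eq_M} gives
\begin{gather*}
M_{pq}=O(1),\qquad M_{bp}\sim\frac{4}{p\varphi^2},\qquad M_{pb}\sim-\frac{4}{p\varphi^2},\\
M_{ap}\to\frac32,\qquad M_{pa}\to\frac12,\qquad M_{ab}\to3,\qquad M_{ba}\le-1.
\end{gather*}

Put $C=\hC$. Take a point of~$C$, and let $Z=z_1+\dots+z_m$. The inequality $w_a\le0$ gives $x\ge-|z_a|/3$. The inequality $w_p\ge0$ gives
\begin{equation}\label{eq_wall}
\ell_p(X)\ge M_{pa}|z_a|-O(Z).
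\end{equation}
As $M_{pa}>1/3$, it follows that $y_p\ge-O(\theta Z/\varphi)$. Now $w_b\le0$ implies that
\begin{equation}\label{eq_budget}
x+|z_a|+z_b+8\sum_{p}\max(y_p,0)+\frac{Z}{m\varphi^2}\le8.
\end{equation}
Here $x+|z_a|\ge\frac23|z_a|$. Therefore $C$ is compact, and on it
$$
x\ge-4,\qquad Z=O(\varphi^2),\qquad |y|\le1+o(1),\qquad g\le z_b+Z\le8.
$$
On the flap, $w_a=0$ gives $3x\le 3z_b+o(1)$. Since $z_b\le8-x$, we obtain $x\le4+o(1)$ there.

By~\eqref{eq_wall} and~\eqref{eq_f0}, we have $f_0(X)=O(\varphi^2)$. If $X\notin V$, then \eqref{eq_wall} also gives $|z_a|=O(\varphi^2)$. Hence $g\ge z_a-f_0(X)>-\eta$ for small~$\varphi$. This proves~(3).

Define $y^o$ by the equations $\ell_p(o)=\lambda M_{bp}$, $p=1,\dots,m$, where $\lambda=\varphi^3/(80m\theta)$. Then $y^o_p\to1/(20mp)$, which completes the proof of~(2). Let $A$ be a set of walls, $M_A$ the corresponding principal submatrix, and $e$ the column $(M_{bp})_{p\in A}$. The corresponding piece of~$W_b$ takes at~$o$ the value
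$$
\ell_b(o)-\lambda\, e^TM_A^{-1}e.
$$
We have $\ell_b(o)<0$, and $e^TM_A^{-1}e\ge0$ by~\eqref{eq_energy} applied to the vector~$M_A^{-1}e$. This proves~(4).

On~$U$ we have $y_p\ge\rho/2$ and $1<-\ell_b<3$. So $\ell_p\ge\rho\varphi^{-3}/3$ for all walls, the ground sheet has $z=0$, and $W_a,W_b<0$. Put $z_b=-\ell_b(X)$ and let all other variables be zero. Then $w_b=0$, $w_a<0$, and $w_p=\ell_p-O(\varphi^{-2})>0$. Thus the point of $C\setminus G$ over $X\in U$ lies in~$E_{\{b\}}$ and has $g=z_b>1$. This gives~(1), once we know that $C$ is a crinkle.

The system has $n$ indices, so $(X,z)\mapsto(z,w)$ identifies $\Pi\times\R^n$ with an affine hyperplane in~$\R^{2n}$. Conditions (W), (A), (B) define in~$\R^{2n}$ the cone over the boundary of an $n$-dimensional cross-polytope, whose vertices lie on the $2n$ coordinate axes. The section~$C$ of this cone is compact and has more than one point. Hence the hyperplane misses the origin and meets one of the $2n$ edges of the cone. If it met an edge and missed an adjacent one, the section would be unbounded. So it meets all the edges, and $C$ is isomorphic to the boundary of the cross-polytope. The base $z_a=z_b=0$ is the star of the edge joining the vertices on the $w_a$-axis and the $w_b$-axis. It is a ball whose interior is given by $w_a\ne0$, $w_b\ne0$, as required.

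\subsection{The funnel: Proof of Lemma~\ref{lem_funnel}}

We begin with a criterion for being a ball.

\begin{lem}\label{lem_star}
Let $H$ be a continuous PL function on~$\R^k$ made up of finitely many affine functions, all of which are negative at a point~$o$. If the set $\{H\le0\}$ is compact, then it is a PL ball with interior $\{H<0\}$.
\end{lem}

\begin{proof}
Along a ray from~$o$, the function~$H$ increases strictly near each of its zeros. So it has exactly one zero on each ray. Thus the set is a polyhedral cone neighbourhood of~$o$ with base $\{H=0\}$, and is a PL ball by~\cite[Ch.~2]{RS72}.
\end{proof}

Take a small $\omega>0$ with $22\tan\omega<\gamma$. Choose distinct unit vectors $v_1,\dots,v_N\in\R^m$ such that
\begin{equation}\label{eq_net}
\max_{1\le p\le N}(-v_p\cdot y)\ge|y|\cos\omega\qquad\text{for all }y\in\R^m.
\end{equation}
Put $v_0=0$. Let $\delta$ be small and $\delta_p=\delta^{p+1}$. The walls are $p=0,1,\dots,N$, and
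$$
\ell_p=\alpha_px+v_p\cdot y,\qquad \ell_b=x-11,\qquad \ell_a=-3(x-\gamma),
$$
where $\alpha_p>0$ is chosen so that $\mu_p=1-\theta^2\delta_p$. All pieces of~$W_b$ equal~$-11$ at the origin, which proves~(4).

Fix~$\delta$ and let $\theta\to0$. For distinct walls $p,q$ we have
$$
r_{pq}\to\frac{|v_p-v_q|^2}{\delta_q-\delta_p},\qquad r_{bp}\to\frac{|v_p|^2}{\delta_p},\qquad r_{ap}\to2,\qquad r_{ab}=2.
$$
Below, $o(1)$ and the word ``limit'' refer to $\delta\to0$, with $\theta$ arbitrary below a bound depending on~$\delta$. At the end, $\delta$ is fixed.

For $X\in Q$ put $z_0=-\alpha_0x\ge\alpha_0\gamma$, and let all other variables be zero. Then $w_0=0$. For $p\ge1$ we have $w_p>0$, because $M_{p0}\to+\infty$. This proves~(3).

Let $C$ be the set~$\hC$ for the system with the wall~$0$ deleted. Use the variables $\tau_p=z_p/\delta_p$, $p=1,\dots,N$, and $\sigma=z_b/\delta_N$. Put $\tilde x=x-z_a$ and $T=\sum\tau_p$. Up to $o(1)$ in all coefficients, and with $z_0=0$, we have
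\begin{equation}\label{eq_limit}
\begin{gathered}
w_p=\tilde x+v_p\cdot y+\sum_{1\le q<p}|v_p-v_q|^2\tau_q-[p=N]\,\sigma,\qquad p=1,\dots,N,\\
w_b=\tilde x+T-11,\qquad w_a=z_a-3(x-\gamma),\qquad w_0=\tilde x.
\end{gathered}
\end{equation}
Here a bracket equals~$1$ if the condition in it holds, and~$0$ otherwise.

In the limit, $w_a\le0$ means $\tilde x\ge\gamma+\frac23|z_a|$, and $w_b\le0$ means $\tilde x+T\le11$. So $x$, $z_a$, and~$\tau$ are bounded. The inequalities $w_p\ge0$ and~\eqref{eq_net} then bound $y$ and~$\sigma$. Thus the limit inequalities define a non-empty bounded polyhedron. Consequently, in these variables the sets~$C$ are uniformly bounded, and they lie within~$o(1)$ of the solution set of (W), (A), (B) for the limit formulae~\eqref{eq_limit}. In particular, $w_0>0$ on~$C$. So $C$ is an open and closed subset of the set~$\hC$ for the whole system.

Let $X\in B$. Then all walls are positive at~$X$, the ground sheet has $z=0$, and $W_a,W_b<0$. The point of~$E_{\{b,N\}}$ over~$X$ has
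$$
\tau_N=11-x+o(1),\qquad \sigma=x+v_N\cdot y+o(1),\qquad w_p=x+v_p\cdot y+o(1)\quad(p<N),
$$
and $w_a<0$. Since $11-x\ge\frac12$ and $x+v_p\cdot y\ge\frac3{10}$, this point lies in~$C$, and $g=\delta_N(\tau_N+\sigma)>\delta_N/2$. This gives~(1) with $\eta=\delta_N/2$, once we know that $C$ is a crinkle.

To prove~(2), put $\bar v=\sum\tau_pv_p$, $\hat x=\tilde x+T$, and $\hat y=y-2\bar v$. For $\sigma=0$ the first line of~\eqref{eq_limit} becomes
\begin{equation}\label{eq_J}
w_p=\hat x+v_p\cdot\hat y+\sum_{q=1}^NJ_{pq}\tau_q,\qquad J_{pq}=1-[q>p]\,|v_p-v_q|^2.
\end{equation}
Consider a limit solution with $\sigma=0$. By~\eqref{eq_J}, we have $\hat x+T+v_p\cdot\hat y\ge0$ for all~$p$. So $|\hat y|\cos\omega\le\hat x+T\le22$. On the other hand,
$$
0=\sum_p\tau_pw_p=\tilde xT+\bar v\cdot y+T^2-|\bar v|^2.
$$
Hence
$$
|y|^2-\tilde x^2=|\hat y|^2-(\hat x+T)^2\le(22\tan\omega)^2,
$$
and so $|y|\le\tilde x+\gamma$. In the limit, (A) gives $\tilde x=\max(x,3\gamma-2x)$. So this estimate concerns only~$X$, and by Lemma~\ref{lem_order}(1) it holds up to~$o(1)$ on all of~$C$. On the flap we get
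$$
x\le\gamma+o(1),\qquad |y|\le4\gamma-2x+o(1),\qquad f=z_a+o(1)=3(x-\gamma)+o(1).
$$
By~\eqref{eq_f0}, there we also have $0\le f_0\le4\gamma-3x+o(1)$. Since $-g=f_0-f$, inequalities~\eqref{eq_flap} follow.

It remains to show that $C$ is a crinkle. The part of~$C$ with $z_b=0$ is the union of~$\Omega$, where $z_a=0$, and a set~$\Phi$, where $w_a=0$. On each of them eliminate~$z_a$, and replace $x,y$ by the coordinates $\hat x$ and~$\hat y$, where now $\hat x$ means exactly $w_b+11$. Up to $o(1)$ in the coefficients, the functions~$w_p$ are given by~\eqref{eq_J}. To the same accuracy, the remaining inequality ($w_a\le0$ on~$\Omega$, or $z_a\le0$ on~$\Phi$) is a positive multiple of
$$
H=\gamma-\hat x+T\le0.
$$

Subtracting from each row the next one, we find that the principal minor of~$J$ with indices $p_1<\dots<p_k$ equals $\prod_i|v_{p_i}-v_{p_{i+1}}|^2>0$. So Proposition~\ref{propos_LCP} applies to~$J$ and to all matrices near it. Thus (W) makes $\tau$, and hence~$H$, a PL function of $(\hat x,\hat y)\in\R^d$, whose affine pieces tend to those of the limit problem. If $\tau=0$, the limit piece of~$H$ is $\gamma-\hat x$. Otherwise let $p$ be the largest index among the eliminated variables. Then $w_p=0$ gives $T=-\hat x-v_p\cdot\hat y$, and the limit piece is $\gamma-2\hat x-v_p\cdot\hat y$. All these functions are negative at the points $(1,0)$ and~$(11,0)$.

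Each of $\Omega$ and~$\Phi$ is thereby identified with a compact set $\{H\le0,\ \hat x\le11\}$. By Lemma~\ref{lem_star}, this set is a PL ball with interior $\{H<0,\ \hat x<11\}$, and its face $\hat x=11$ is a PL $(d-1)$-ball. The complementary face $H=0$ is then a PL ball too, and it corresponds to $\Omega\cap\Phi$. So $\Omega\cup\Phi$ is a PL ball whose boundary is given by $w_b=0$, see~\cite[Ch.~3]{RS72}. By Lemma~\ref{lem_order}(1), $C$ is the double of this ball. Hence it is a PL sphere and a crinkle.

\subsection{Change of the constant terms}

Fix all parameters, and change the constant terms of either system slightly. The set~$C$ and its flap are finite unions of bounded polyhedra, and only the right-hand sides of their defining inequalities change. So the new sets lie in arbitrarily small neighbourhoods of the old ones. The function~$f_0$ and the finitely many pieces of~$W_b$ also change slightly. Hence the strict inequalities in both lemmas persist, and so does assertion~(3) of Lemma~\ref{lem_wedge}, by compactness.

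Each statement that a part of $C$ or~$G$ lies in one plane~$E_A$ was verified by strict inequalities on a compact set. Finally, the proofs that $C$ is a crinkle used, apart from the matrices, only compactness and strict inequalities: those over~$U$ for the wedge, and $w_0>0$ on~$C$ together with the signs of the pieces of~$H$ at two points for the funnel. So all assertions persist. This completes the proofs of Lemmas~\ref{lem_wedge} and~\ref{lem_funnel}.

\section{Conclusion}\label{section_concl}

We add two remarks. First, take any embedded polyhedron in~$\X^n$, place $k$ small polyhedra from Theorem~\ref{theorem_main} next to it, and join a facet of each to it by a thin rigid tube. The result is homeomorphic to the original polyhedron and flexes with $k$ independent parameters. So every topological type of embedded polyhedra in~$\X^n$ contains flexible ones. Second, our polyhedra in~$\bS^n$ behave differently from the embedded cross-polytopes of~\cite{Gai15}. The volumes of the latter vary, whereas by~\cite{Gai17} a sufficiently small flexible polyhedron has constant volume.

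Our examples have many vertices, and the proof guarantees embeddedness only on a short interval of the flexion. This suggests the following problems.

\begin{problem}
Find the least number of vertices of an embedded flexible polyhedron in~$\E^4$. Does the corresponding number for~$\E^n$ grow polynomially in~$n$?
\end{problem}

\begin{problem}
For $n\ge4$, is there an embedded flexible polyhedron in~$\E^n$ none of whose dihedral angles is constant?
\end{problem}

\end{document}
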